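\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\dbG}{\mathbb G}
\newcommand{\dbF}{\mathbb F}
\newcommand{\dbZ}{\mathbb Z}
\newcommand{\dbR}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\orth}{\operatorname{orth}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title{A sharp criterion for property (T) for Kac-Moody groups over rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Kac-Moody groups, property (T)}

\begin{abstract}
Let $A$ be an indecomposable $2$-spherical generalized Cartan matrix of size at least $2$, and let $\rho(A)$ be the spectral radius of its Dynkin diagram, where an edge of multiplicity $k$ has weight $\sqrt k$. Let $R$ be a finitely generated commutative ring whose smallest residue field has $q$ elements. We show that the Kac-Moody group $\dbG_A(R)$ has property $(T)$ if and only if $\rho(A)<\sqrt q+1/\sqrt q$.
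\end{abstract}
\maketitle

\section{Introduction}

A generalized Cartan matrix (GCM) $A=(a_{ij})$ and a commutative ring $R$ determine a simply-connected Kac-Moody group $\dbG_A(R)$, given by a Steinberg-type presentation. This paper determines when that group has Kazhdan's property $(T)$, for indecomposable $A$ of size $d\geq2$ and finitely generated $R$. It is well known that $A$ must be \emph{$2$-spherical}, that is, $a_{ij}a_{ji}\leq 3$ for $i\neq j$; otherwise the group acts on a tree without a fixed point.

Dymara and Januszkiewicz \cite{DJ} proved property $(T)$ over finite fields of size exponential in $d$. The bound was lowered in \cite{EJ,Ka,Op}. Ershov and Rall \cite{ER} treated finitely generated rings. Write $m(R)$ for the least index of a proper ideal of $R$, and put $M=\max_{i\ne j}|a_{ij}|$. Their theorem gives property $(T)$ when $M!$ is invertible in $R$ and $m(R)$ is at least
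$$(2d-2)^2,\qquad 3(2d-2)^4,\qquad 188(2d-2)^{16}$$
for $M=1,2,3$, respectively.

The sharpest earlier results concern locally compact groups acting on buildings. For these groups Kassabov's criterion \cite{Ka} gives property $(T)$ when a deformation of the Tits form is positive definite; see \cite{CT,CLT}. Caprace, Lou\'e and Thom \cite{CLT} recently obtained a partial converse from Hecke modules of Lorentzian signature. It applies, for instance, when deleting one vertex leaves a spherical or affine diagram. In general the deformed form can have arbitrarily large negative index.

Let $D(A)$ be the symmetric matrix with zero diagonal and off-diagonal entries $\sqrt{a_{ij}a_{ji}}$, and let $\rho(A)$ be its largest eigenvalue. Put $\theta(q)=\sqrt q+1/\sqrt q$. Over $\dbF_q$, the deformed Tits form has matrix $1-D(A)/\theta(q)$.

\begin{Theorem}\label{thm:main}
Let $A$ be an indecomposable $2$-spherical GCM of size $d\geq 2$, let $R$ be a nonzero finitely generated commutative ring, and let $q=m(R)$. Then $\dbG_A(R)$ has property $(T)$ if and only if
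$$\rho(A)<\sqrt q+\frac1{\sqrt q}.$$
\end{Theorem}

There is no invertibility hypothesis, and $A$ need not be symmetrizable.

\begin{Corollary}\label{cor:main}
Let $A$ and $R$ be as in Theorem~\ref{thm:main}.
\begin{itemize}
\item[(a)] If $m(R)\geq M(d-1)^2-2$, then $\dbG_A(R)$ has property $(T)$. For each $d$ and $M$ there is a matrix $A$ for which this inequality is also necessary.
\item[(b)] $\dbG_A(\dbZ)$ has property $(T)$ if and only if $\rho(A)<3/\sqrt2$, and then so does $\dbG_A(R)$ for every $R$. This holds in affine type and in type $E_n$ for all $n$, in particular for $E_{10}$.
\item[(c)] There are $N$ and $\eps>0$, depending only on $A$, such that for every finite field $F$ with $\theta(|F|)>\rho(A)$ the group $\dbG_A(F)$ has a generating set of size at most $N$ with Kazhdan constant at least $\eps$.
\end{itemize}
\end{Corollary}

Part (c) answers a question raised in the introduction of \cite{ER}.

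The sufficiency in Theorem~\ref{thm:main} comes from computing exactly, over any finitely generated ring, the angle between the two fundamental rank one subgroups of a Steinberg group of rank $2$ (Theorem~\ref{thm:angle}). The necessity comes from the following result, in which $B$ is the standard Borel subgroup.

\begin{Theorem}\label{thm:nonT}
Let $A$ be an indecomposable $2$-spherical GCM with $\rho(A)\geq\theta(q)$. Then $\dbG_A(\dbF_q)$ has an isometric action on a Hilbert space with unbounded orbits, in which $B$ fixes a point.
\end{Theorem}

Such an action gives an unbounded conditionally negative definite kernel on the chambers of the building, depending only on the Weyl distance. Hence the locally compact completions of $\dbG_A(\dbF_q)$ also fail to have property $(T)$. So for these groups the converse in \cite{CLT} holds with no assumption on the signature.

Our proof uses the signature theorem of \cite{CLT}. The new step is to lower the negative index to $1$ by mapping the group into Kac-Moody groups with larger, sparser diagrams, and then passing to a limit. The maps come from edge contractions, as in \cite{Li,Ma1}. That subdividing internal paths tends to lower the spectral radius goes back to Hoffman and Smith \cite{HS}.

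\medskip
{\bf Organization:} \S~2 and \S~3 contain the facts we need about Kac-Moody groups and property $(T)$. The angle is computed in \S~4, and Theorem~\ref{thm:nonT} is proved in \S~5. Theorem~\ref{thm:main} and its corollary are deduced in \S~6.

\medskip
{\bf Convention:} Rings are commutative and unital, and representations of groups are unitary.

\section{Preliminaries on Kac-Moody groups}

\subsection{The groups}\label{sec:groups}
We denote the simple roots by $\alpha_i$, with $\la\alpha_i^\vee,\alpha_j\ra=a_{ij}$, and the Weyl group by $W=\la s_i\ra$. Roots are real unless stated otherwise, and \emph{spherical} means of finite type. In the Dynkin diagram, $i$ and $j$ are joined by an edge of multiplicity $a_{ij}a_{ji}$.

We use the presentation of $\dbG_A(R)$ in \cite[\S~2.2]{ER}. The group is generated by root subgroups $X_\gamma=\{x_\gamma(r):r\in R\}$, which satisfy the Chevalley commutator formula for prenilpotent pairs. The subgroup $G_i=\la X_{\alpha_i},X_{-\alpha_i}\ra$ contains an element $\tilde s_i$ conjugating each $X_\gamma$ to $X_{s_i\gamma}$. Thus the $G_i$ generate $\dbG_A(R)$. If $a_{ij}=0$, then $G_i$ and $G_j$ commute. If $a_{ij}a_{ji}=1,2,3$, they generate a quotient of the Steinberg group of type $A_2,B_2,G_2$, respectively. Surjections of rings induce surjections of groups.

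For a field $F$, the group $\dbG_A(F)$ is Tits' minimal Kac-Moody group; see \cite{Ma2}. It has a $BN$-pair in which $B$ is generated by the torus and the positive root subgroups. Over $\dbF_q$, every panel of the building has $q+1$ chambers.

\begin{Lemma}\label{lem:deep}
For $g\in\dbG_A(F)$, we have $X_\gamma\subseteq gBg^{-1}$ for all but finitely many positive roots $\gamma$.
\end{Lemma}
\begin{proof}
Let $v$ be the highest weight vector of an integrable module over $F$ with regular dominant highest weight. The stabilizer of the line $Fv$ is $B$. The vector $gv$ involves finitely many weights, so $X_\gamma$ fixes it once the height of $\gamma$ is large.
\end{proof}

\begin{Theorem}[Marquis \cite{Ma1}]\label{thm:marquis}
Let $\beta_1,\dots,\beta_d$ be linearly independent positive real roots of a GCM $A'$, such that no $\beta_i-\beta_j$ is a real or imaginary root. Then $A=(\la\beta_i^\vee,\beta_j\ra)$ is a GCM, and for every field $F$ the assignment $x_{\pm\alpha_i}(r)\mapsto x_{\pm\beta_i}(r)$ defines a homomorphism $\dbG_A(F)\to\dbG_{A'}(F)$.
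\end{Theorem}

This homomorphism maps $B$ into $B$, and $\tilde s_i$ to a lift of the reflection in $\beta_i$.

\subsection{Steinberg groups of rank $2$}\label{sec:rank2}
Let $\Phi$ be of type $A_2$, $B_2$ or $G_2$, and let $k=1,2,3$ accordingly. Fix a base $\{\alpha,\beta\}$ with $\alpha$ long. Put $\gamma_i=\alpha+i\beta$ for $0\leq i\leq k$, and $\gamma_4=2\alpha+3\beta$ if $k=3$. In $\Gamma=\St_\Phi(R)$ we have
\begin{equation}\label{eq:conj}
x_\beta(s)x_\alpha(r)x_\beta(-s)=\prod_{i=0}^k x_{\gamma_i}(\pm rs^i),
\end{equation}
up to a factor in $X_{\gamma_4}(rR)$ when $k=3$. In that case we also have
\begin{equation}\label{eq:g2}
\begin{split}
[x_{\gamma_3}(r),x_\alpha(s)]&=x_{\gamma_4}(\pm rs),\\
[x_{\gamma_1}(r),x_\beta(s)]&=x_{\gamma_2}(\pm2rs)\,x_{\gamma_3}(\pm3rs^2)\,x_{\gamma_4}(\pm3r^2s).
\end{split}
\end{equation}

For an ideal $I$ and $\delta\in\{\alpha,\beta\}$, set
$$U(I)=\prod_{\gamma>0}X_\gamma(I),\qquad N_\delta(I)=\prod_{\gamma>0,\ \gamma\neq\delta}X_\gamma(I),\qquad G_\delta=\la X_\delta,X_{-\delta}\ra.$$
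Define $U^-(I)$ and $N^-_\delta(I)$ in the same way with negative roots, and write $U=U(R)$, $N_\delta=N_\delta(R)$. The group $U(I)$ is normal in $U$, with quotient $U(R/I)$. The group $G_\delta$ normalizes $N_\delta(I)$ and $N_\delta^-(I)$, and it acts on $N_\delta(R/I)$ through $\SL_2(R/I)$. Let $\Gamma(I)$ be the normal closure of all the $X_\gamma(I)$, so that $\Gamma/\Gamma(I)=\St_\Phi(R/I)$. Part (a) of the next lemma is in the spirit of Stepanov's generation theorem \cite{Ste}.

\begin{Lemma}\label{lem:normal}
{\rm (a)} $\Gamma(I)\subseteq\la U,U^-(I)\ra$.

{\rm (b)} If $R=R_1\times R_2$, then $X_\gamma(R_1)$ commutes with $X_{\gamma'}(R_2)$ for all roots $\gamma,\gamma'$.
\end{Lemma}
\begin{proof}
For $\delta=\beta$ put $(\gamma,\gamma')=(\alpha+\beta,-\alpha)$. For $\delta=\alpha$ and $k=1,2,3$, let $(\gamma,\gamma')$ be, respectively,
$$(\alpha+\beta,-\beta),\qquad(\alpha+\beta,-\alpha-2\beta),\qquad(2\alpha+3\beta,-\alpha-3\beta).$$
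If $e$ is an idempotent and $s\in eR$, then $[x_\gamma(e),x_{\gamma'}(s)]$ is a product of $x_\delta(\pm s)$ and of factors $x_\eta(t)$ with $\eta\neq\pm\delta$ and $t\in sR$.

(a) Let $\Theta$ be generated by the $U$-conjugates of all the root subgroups $X_\eta(I)$. Let $\Theta_\delta\subseteq\Theta$ be generated by $N_\delta(I)$ and the $N_\delta$-conjugates of $N^-_\delta(I)$. Then $\Theta_\delta$ is normalized by $G_\delta N_\delta\supseteq U$. Taking $e=1$ above shows that it contains $X_\delta(I)$, and hence also $X_{-\delta}(I)$. So $\Theta_\delta=\Theta$. Thus $\Theta$ is normalized by both $G_\alpha$ and $G_\beta$, and equals $\Gamma(I)$.

(b) Only opposite roots need an argument, and every root belongs to a base. Let $e$ be the identity of $R_1$. By the above, $X_\delta(R_1)$ lies in the group generated by the $X_\eta(R_1)$ with $\eta\neq\pm\delta$. These commute with $X_{-\delta}(R_2)$.
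\end{proof}

If $F$ is a field with $r$ elements, then $\St_\Phi(F)$ is the simply-connected Chevalley group \cite[\S~6, Theorem~9]{St}. Its building is an $(r+1)$-regular bipartite graph. By \cite{FH}, the adjacency operator has norm $\sqrt{kr}$ on functions that sum to zero on each side. The same bound holds for functions with values in a Hilbert space.

\section{Property $(T)$}

For background see \cite{BHV}. For subgroups $H,K$ of a group, the \emph{orthogonality constant} $\orth(H,K)$ is the supremum of $|\la v,w\ra|$ over unit vectors $v\in V^H$, $w\in V^K$ and over representations $V$ of $\la H,K\ra$ without nonzero invariant vectors. It vanishes if $H$ and $K$ commute.

\begin{Theorem}[Kassabov]\label{thm:kassabov}
Let a discrete group $G$ be generated by subgroups $H_1,\dots,H_d$, each contained in a subgroup with property $(T)$. Suppose that $\orth(H_i,H_j)\leq\eps_{ij}=\eps_{ji}$ for $i\neq j$, and that the matrix with diagonal entries $1$ and off-diagonal entries $-\eps_{ij}$ is positive definite. Then $G$ has property $(T)$.
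\end{Theorem}

Indeed, $\bigcup H_i$ is a Kazhdan subset by \cite[Theorem~1.2 and Observation~2.1]{Ka}. The first hypothesis allows us to replace it by a finite set.

\begin{Theorem}[Ershov, Jaikin-Zapirain and Kassabov \cite{EJK}]\label{thm:EJK}
If $R$ is finitely generated and $\Phi$ is as in \S~\ref{sec:rank2}, then $\St_\Phi(R)$ has property $(T)$.
\end{Theorem}

A group with an unbounded isometric action on a Hilbert space does not have property $(T)$. Every conditionally negative definite function $\psi$ has the form $\psi(g)=\|go-o\|^2$ for some isometric action and some point $o$. We will obtain such functions from the following classical fact (compare \cite{FaH}). A symmetric kernel has \emph{at most one negative square} if each of its finite Gram matrices has at most one negative eigenvalue.

\begin{Lemma}\label{lem:log}
Let $\kappa$ be a real symmetric left-invariant kernel on a group, with $\kappa(g,g)=1$. If $-\kappa$ has at most one negative square, then $g\mapsto\log|\kappa(1,g)|$ is conditionally negative definite.
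\end{Lemma}
\begin{proof}
Put $a_g=\kappa(1,g)$. The kernel $a_ga_h-\kappa(g,h)$ is a Schur complement of the entry $-\kappa(1,1)=-1$, so it is positive semidefinite. Hence $|a_g|\geq1$, and $z(g,h)=1-\kappa(g,h)/(a_ga_h)$ is positive semidefinite with $|z|<1$. The claim follows from
$$\log|\kappa(g,h)|=\log|a_g|+\log|a_h|-\sum_{n\geq1}z(g,h)^n/n.\qedhere$$
\end{proof}

\section{Orthogonality constants in Steinberg groups of rank $2$}

We keep the notation of \S~\ref{sec:rank2}. In this section $R$ is nonzero and finitely generated, $q=m(R)$, and $c=\sqrt{kq}/(q+1)$. Note that $\sqrt{kr}/(r+1)\leq c$ for $r\geq q$.

\begin{Theorem}\label{thm:angle}
In $\Gamma=\St_\Phi(R)$ we have $\orth(G_\alpha,G_\beta)=c$.
\end{Theorem}

Let $V$ be a representation of $\Gamma$. Let $p_\delta$, $E_\gamma$ and $Q_I$ be the projections onto the vectors fixed by $G_\delta$, $X_\gamma$ and $U(I)$, respectively. The operator $Q_Ip_\delta$ is the projection onto the vectors fixed by $G_\delta N_\delta(I)$. Therefore
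\begin{equation}\label{eq:commute}
Q_I\text{ commutes with $p_\alpha$ and $p_\beta$.}
\end{equation}
Also $Q_IQ_J=Q_{I+J}$. Let $V_J$ be the orthogonal complement in $V^{U(J)}$ of all the $V^{U(I)}$ with $I\supsetneq J$. By Noetherian induction, $V=\bigoplus_J V_J$. Each $V_J$ is invariant under $U$, $p_\alpha$ and $p_\beta$. It is a representation of $U(R/J)$ in which $U(I)$ has no nonzero fixed vector, for any nonzero ideal $I$ of $R/J$.

\begin{Lemma}\label{lem:levels}
Let $J\neq R$, and let $v,w\in V_J$ be unit vectors fixed by $G_\alpha$ and $G_\beta$, respectively.
\begin{itemize}
\item[(a)] If $R/J$ is infinite, then $\la v,w\ra=0$.
\item[(b)] If $R/J$ is finite and not reduced, then $|\la v,w\ra|\leq c$.
\item[(c)] If a field $F$ with $r$ elements is a direct factor of $R/J$, then $\|E_\beta v\|^2$ and $\|E_\alpha w\|^2$ are at most $k/(r+1)$.
\end{itemize}
\end{Lemma}

\begin{proof}
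(a) We show that $E_\alpha E_\beta=0$ on $V_J$. Here $I$ ranges over ideals of finite index in $R$; none of the groups $U(I)$ fixes a nonzero vector of $V_J$. For $j\geq1$ put $U_j(I)=\prod_{i\geq j}X_{\gamma_i}(I)$. Let $H_j$ be the closure of the directed union of the spaces $V_J^{U_j(I)}$. The $H_j$ form an increasing chain of $U$-invariant subspaces which ends with $V_J$.

On $V_J^{U_1(I)}$ the groups $X_\alpha(I)$ and $X_\beta(I)$ act centrally. So the range of $E_\alpha E_\beta$ there is fixed by $U(I)$, and is zero. This settles $H_1$.

It remains to treat, for given $j$ and $I$, the $U_{j+1}(I)$-fixed part of $H_{j+1}\ominus H_j$. On this space $X_{\gamma_j}(I)$ acts centrally. The Pontryagin dual $\widehat I$ is an $R$-module, and $R$ has countably many ideals. So we may decompose the space and assume that the spectral measure of $X_{\gamma_j}(I)$ is carried by characters $\chi\in\widehat I$ with a fixed annihilator $\mathfrak a$. If $\mathfrak a$ has finite index, so does $\mathfrak aI$; the summand then lies in $H_j$ and is zero. Otherwise choose a prime $\mathfrak p\supseteq\mathfrak a$ of infinite index, and an infinite set $S\subseteq R$ of elements that are distinct modulo $\mathfrak p$.

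Put $y_s(r)=x_\beta(s)x_\alpha(r)x_\beta(-s)$, and let $e_s$ be the projection onto the vectors fixed by $Y_s=y_s(I)$. For an $X_\beta$-fixed vector $\eta$, the norm $\|e_s\eta\|$ does not depend on $s$, and it is at least $\|E_\alpha\eta\|$. So it suffices to prove that $\sum_{s\in S}e_s\leq3$.

Suppose that $j\leq k$. Then $N_\beta(I)$ acts through an abelian group, with characters $(\xi_0,\dots,\xi_j)\in\widehat I^{\,j+1}$, where $\xi_j=\chi$. By \eqref{eq:conj}, such a character is trivial on $Y_s$ exactly when $\sum_i\pm s^i\xi_i=0$. If this held for $j+1$ elements of $S$, their Vandermonde determinant would lie in $\mathfrak a\subseteq\mathfrak p$, which is impossible. Hence $\sum_{s\in S} e_s\leq j$.

Suppose that $j=4$, and let $s\neq s'$ in $S$. By \eqref{eq:conj} and \eqref{eq:g2},
$$[y_s(r),y_{s'}(r')]=x_{\gamma_4}(\pm(s-s')^3rr').$$
If $\eta$ is fixed by $Y_s$, the spectral measure of $y_{s'}(r')\eta$ for the group $Y_s\times X_{\gamma_4}(I)$ is therefore carried by the pairs $(\pm(s-s')^3r'\chi,\chi)$. So these vectors are pairwise orthogonal for $r'\in I$ distinct modulo $\mathfrak p$, and there are infinitely many such $r'$. They all have the same inner product with any $Y_{s'}$-fixed vector, so that inner product is zero. Thus $e_se_{s'}=0$ and $\sum_{s\in S} e_s\leq1$.

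(b) Choose a minimal ideal $I$ of $R/J$ inside the nilradical. Then $I^2=0$, and $I$ is a line over a residue field $F$, of size $r\geq q$. The group $U(I)$ is an $F$-vector space. Identify its characters with linear functionals $\xi=(\xi_\beta,\xi_0,\xi_1,\dots)$, where $\xi_i$ corresponds to $\gamma_i$. Let $\mu_v,\mu_w$ be the spectral measures of $v,w$. They are carried by the nonzero $\xi$ with $\xi_0=0$ and with $\xi_\beta=0$, respectively. For $j\geq1$ let
$$S_j=\{\xi:\ \xi_\beta=\xi_0=\dots=\xi_{j-1}=0\neq\xi_j\},\qquad a_j=\mu_v(S_j),\quad b_j=\mu_w(S_j),$$
with $a_j=b_j=0$ if $\gamma_j$ is not defined. Then $|\la v,w\ra|\leq\sum_j\sqrt{a_jb_j}$.

By \eqref{eq:conj}, $G_\beta$ acts on $(\xi_0,\dots,\xi_k)$ as $\SL_2(F)$ acts on the binary forms $f=\sum\pm\xi_is^it^{k-i}$. If $\xi\in S_j$ with $j\leq k$, then $f$ has a zero of multiplicity $j$ at $s=0$. On $S_4$ we have $f=0$. A nonzero form has at most $k$ zeros, counted with multiplicity, among the $r+1$ points of the projective line. So the $G_\beta$-invariance of $\mu_w$ gives
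$$\frac{r+1}{k}\sum_{j\leq k}jb_j+b_4\leq1.$$
By the Cauchy-Schwarz inequality,
$$|\la v,w\ra|^2\leq\frac k{r+1}\sum_{j\leq k}\frac{a_j}j+a_4.$$

The group $G_\alpha$ fixes $\xi_2$, and acts on $(\xi_\beta,\xi_1)$ and on $(\xi_3,\xi_4)$ by the standard representation. Let $m_1,m_2,m_3$ be the $\mu_v$-measures of the sets on which the first nonzero block is $(\xi_\beta,\xi_1)$, $\xi_2$, $(\xi_3,\xi_4)$, respectively. By invariance,
$$a_1\leq \frac{m_1}{r+1},\qquad a_2\leq m_2,\qquad a_3\leq\frac{rm_3}{r+1},\qquad a_4\leq\frac{m_3}{r+1}.$$
Since $m_3=0$ unless $k=3$, we obtain
$$|\la v,w\ra|^2\leq\frac{km_1}{(r+1)^2}+\frac{km_2}{2(r+1)}+\frac{(2r+1)m_3}{(r+1)^2}\leq\frac{kr}{(r+1)^2}\leq c^2.$$

(c) We treat $v$; the argument for $w$ is the same. The function $n\mapsto\la nv,v\ra$ on $N_\alpha(F)$ is $\SL_2(F)$-invariant. The sum $\sum_{n\in N_\alpha(F)}nv$ is fixed by $U(F)$, so it is zero.

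In the building of $\St_\Phi(F)$, let $\{o,y\}$ be the edge fixed by the negative Borel subgroup, with $o$ fixed by $G_\alpha(F)$. The group $N_\alpha(F)$ acts freely on the orbit $O=N_\alpha(F)o$. Define $f(no)=nv$, and $f=0$ off $O$. The group $P=G_\alpha(F)N_\alpha(F)$ preserves $O$ and the inner products between the values of $f$. It is transitive on the set of neighbours of $O$. The neighbours of $y$ in $O$ are the $r$ vertices $x_\beta(t)o$, so $O$ has $|O|(r+1)/r$ neighbours.

Apply the adjacency operator to $f$. At every neighbour of $O$ the result has norm $r\|v'\|$, where $v'$ is the average of $v$ over $X_\beta(F)$. Hence
$$|O|\,\frac{r+1}r\,r^2\|v'\|^2\leq kr\,|O|.$$
Finally, $\|E_\beta v\|\leq\|v'\|$.
\end{proof}

\begin{Lemma}\label{lem:parabolic}
Suppose that $V^\Gamma=0$ and that $R/I$ is a product of finitely many finite fields. Let $v\in V^{G_\alpha}$ and $w\in V^{G_\beta}$ both be fixed by $U$ and $U^-(I)$. Then $|\la v,w\ra|\leq c\|v\|\|w\|$.
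\end{Lemma}
\begin{proof}
By Lemma~\ref{lem:normal}(a), $v$ and $w$ lie in a representation of $\St_\Phi(R/I)$. By Lemma~\ref{lem:normal}(b), it splits into summands on each of which $\St_\Phi(F)$ has no invariant vectors, for some factor $F$ of $R/I$. So we may assume that $R=F$ is a field, of size $r\geq q$.

The torus $T$ is the product of $T\cap G_\alpha$ and $T\cap G_\beta$. Hence averaging $v$ and $w$ over $T$ does not change $\la v,w\ra$. After averaging, they are fixed by the two standard maximal parabolic subgroups. Then $g\mapsto gv$ and $g\mapsto gw$ are functions on the two sides of the building, each with sum zero. The bound on the adjacency operator gives $(r+1)|\la v,w\ra|\leq\sqrt{kr}\,\|v\|\|w\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:angle}]
The value $c$ is attained in the permutation representation on the edges of the building of $\St_\Phi(\dbF_q)$. Suppose that $\lambda=\orth(G_\alpha,G_\beta)>c$.

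By Theorem~\ref{thm:EJK}, an ultraproduct of representations of $\Gamma$ without invariant vectors again has none. So the supremum $\lambda$ is attained in some $V$ with $V^\Gamma=0$. Call a pair $(v,w)$ in $V$ \emph{extremal} if $p_\beta v=\lambda w$ and $p_\alpha w=\lambda v$. Nonzero extremal pairs exist. Every extremal pair satisfies $\|v\|=\|w\|$ and $\la v,w\ra=\lambda\|v\|^2$. By \eqref{eq:commute}, its components in the spaces $V_J$ are extremal.

\emph{Step 1.} Suppose that $J\neq R$ and that $V_J$ contains an extremal pair of unit vectors. By Lemma~\ref{lem:levels}(a),(b), the ring $R/J$ is a product of finite fields. If one of them has size $r\geq q+2$, then Lemma~\ref{lem:levels}(c) gives
$$\lambda^2\leq\|E_\beta v\|^2\leq k/(q+3)\leq c^2,$$
a contradiction. So $J$ contains the intersection $I_0$ of the finitely many maximal ideals of index at most $q+1$. Hence all extremal pairs are fixed by $U(I_0)$. Using the base $\{-\alpha,-\beta\}$, we see that they are also fixed by $U^-(I_0)$.

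\emph{Step 2.} If $(v,w)$ is extremal, so is $(Q_Rv,Q_Rw)$. This pair is zero by Step~1 and Lemma~\ref{lem:parabolic}. Thus extremal pairs are orthogonal to $V^U$, and likewise to $V^{U^-(R)}$.

\emph{Step 3.} Let $(v,w)$ be an extremal pair of unit vectors. Since $X_\beta$ commutes with $X_{-\alpha}$, we have
$$\la v,w\ra=\la E_{-\alpha}v,E_\beta w\ra=\la E_\beta v,E_{-\alpha}w\ra.$$
The same holds with the opposite signs, so
\begin{equation}\label{eq:two}
\lambda\leq\|E_\beta v\|\,\|E_{-\alpha}w\|,\qquad\lambda\leq\|E_{-\beta}v\|\,\|E_\alpha w\|.
\end{equation}
By Steps 1 and 2 and Lemma~\ref{lem:levels}(c), each of the four norms is at most $\sqrt{k/(q+1)}$. If $k\leq q$, this gives $\lambda\leq k/(q+1)\leq c$, a contradiction.

\emph{Step 4.} There remains the case $k=3$, $q=2$, in which $\lambda^2>2/3$. Put
$$a=\frac{3+\sqrt5}6,\qquad b=\frac{12+\sqrt3}{18},\qquad\text{so that}\quad ab=0.6657\ldots<\frac23.$$
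We claim that every extremal pair satisfies
\begin{equation}\label{eq:lin}
\|E_\beta v\|^2/a+\|E_\alpha w\|^2/b\leq2\|v\|^2.
\end{equation}
For unit vectors this gives $\|E_\beta v\|\|E_\alpha w\|\leq\sqrt{ab}$, and the same bound holds for the negative roots. Multiplying the inequalities \eqref{eq:two} then yields $\lambda^2\leq ab$, the desired contradiction.

It suffices to prove \eqref{eq:lin} for unit vectors in one $V_J$ with $I_0\subseteq J\neq R$. If $\dbF_3$ is a factor of $R/J$, use Lemma~\ref{lem:levels}(c) and $3/4<b<a$. Otherwise $\dbF_2$ is a factor, and we work in $U(\dbF_2)$. There $G_\alpha$ and $G_\beta$ act on $N_\alpha(\dbF_2)$ and $N_\beta(\dbF_2)$ through $\SL_2(\dbF_2)\cong S_3$.

Put $y_1=x_\beta(1)$, $z_1=x_\alpha(1)$ and $\zeta=x_{\gamma_4}(1)$. The $G_\alpha$-conjugates of $y_1$ are the involutions $y_1$, $y_2=z_1y_1z_1$ and $y_3=x_{\gamma_1}(1)$. By \eqref{eq:g2} and symmetry, their three commutators are the three nontrivial elements of $C=X_{\gamma_3}(\dbF_2)X_{\gamma_4}(\dbF_2)$, which is central in $N_\alpha(\dbF_2)$. By \eqref{eq:conj}, the $y_i$ generate $N_\alpha(\dbF_2)$.

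Let $1-x$ be the squared norm of the $C$-fixed component of $v$. On that component the $y_i$ commute and are never all equal to $1$, so $\sum y_i\leq1$. Under a nontrivial character of $C$, two of the $y_i$ commute and anticommute with the third, so $(\sum y_i)^2\leq5$. By $G_\alpha$-invariance,
\begin{equation}\label{eq:v}
\|E_\beta v\|^2\leq\tfrac12+\tfrac16\la\textstyle\sum y_iv,v\ra\leq\tfrac23(1-x)+ax.
\end{equation}

The $G_\beta$-conjugates of $z_1$ are three involutions $z_1,z_2,z_3=x_{\gamma_3}(1)$, any two of which have commutator $\zeta$. Write $w=w_1+w_2+w_3$ as an orthogonal sum, where $w_1=\frac12(1-\zeta)w$ and $w_2$ is the component fixed by all the $z_i$. Each $w_i$ is $G_\beta$-fixed, so $\la v,w_i\ra=\lambda\|w_i\|^2$. Where $\zeta=-1$ we have $(\sum z_i)^2=3$. Arguing as for \eqref{eq:v}, with $\sigma=(3+\sqrt3)/6$, we get
$$\|\tfrac12(1+z_1)w_1\|^2\leq\sigma\|w_1\|^2,\qquad\|E_\alpha w\|^2\leq\sigma\|w_1\|^2+\|w_2\|^2+\tfrac23\|w_3\|^2.$$

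The vector $\frac12(1-\zeta)v$ is fixed by $z_1$. It has squared norm $2x/3$, because $G_\alpha$ permutes the nontrivial characters of $C$ transitively. Hence $\lambda\|w_1\|\leq\sqrt{2x\sigma/3}$, so $\|w_1\|^2\leq\sigma x$.

The vector $w_2$ is fixed by $C$, $y_1$ and $z_1$, hence by $y_2$. The component of $v$ fixed by $C,y_1,y_2$ has $y_3=-1$, so by symmetry its squared norm is at most $(1-x)/3$. Hence $\|w_2\|^2\leq(1-x)/2$. Altogether,
\begin{equation}\label{eq:w}
\|E_\alpha w\|^2\leq\tfrac23+(\sigma-\tfrac23)\sigma x+\tfrac16(1-x)=\tfrac56(1-x)+bx.
\end{equation}
Since $\frac2{3a}+\frac5{6b}=1.85\ldots<2$, the inequalities \eqref{eq:v} and \eqref{eq:w} imply \eqref{eq:lin}.
\end{proof}

\section{Kac-Moody groups without property $(T)$}

In this section we prove Theorem~\ref{thm:nonT}. Fix $q$, and write $\theta=\theta(q)$ and $G_A=\dbG_A(\dbF_q)$. All GCMs are indecomposable and $2$-spherical. Call $A$ \emph{flexible} if it satisfies the conclusion of Theorem~\ref{thm:nonT}.

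\subsection{Reflection modules}
A \emph{weighting} of $A$ is a matrix $D$ obtained from $D(A)$ by setting the entries of some (possibly none) of the multiple edges to zero. Let $\nu(D)$ be the number of eigenvalues of $D$ that exceed $\theta$. The eigenvalues of $D$ are algebraic integers and $\theta^2=q+2+1/q$ is not, so $\theta$ is never an eigenvalue.

Equip $\cM=\dbR^d$, with standard basis $(e_i)$, with the form $(\cdot,\cdot)$ whose matrix is $1-D/\theta$. This form is nondegenerate, of negative index $\nu(D)$. If $I$ is spherical, the form is positive definite on $\cM_I=\operatorname{span}\{e_i:i\in I\}$, because the submatrix $D_I$ has norm less than $2<\theta$. Put
$$t_i(m)=m-(1+q^{-1})(m,e_i)e_i.$$
These operators are self-adjoint and satisfy $(t_i-1)(t_i+q^{-1})=0$. They also satisfy the braid relations of $W$. If $D_{ij}\neq0$, this is the computation for the reflection representation of the Hecke algebra \cite{CIK}. If $D_{ij}=0$, then $t_i$ and $t_j$ commute, and $s_is_j$ has even order.

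So $t_w$ is defined for each $w\in W$ by a reduced word, and $\cM$ is a module over the Hecke algebra, with $qt_i$ as the standard generators. For $g\in G_A$, define $w(g)\in W$ by $g\in Bw(g)B$.

\begin{Theorem}[Caprace, Lou\'e and Thom \cite{CLT}]\label{thm:CLT}
Let $\cM$ be a module over the Hecke algebra of $(W,q)$, with a nondegenerate symmetric form of finite negative index $p$ for which the $t_i$ are self-adjoint. Suppose that for each spherical $I$ the $t_i$, $i\in I$, fix pointwise a negative definite subspace of dimension $p$. Then the induced form
$$(gB\otimes m,\ hB\otimes m')=(m,t_{w(g^{-1}h)}m')$$
on $\dbR[G_A/B]\otimes\cM$ has negative index $p$.
\end{Theorem}

This is the main theorem of \cite{CLT}, specialized to the building of $G_A$. Our module satisfies its hypothesis, since the $t_i$ with $i\in I$ fix $\cM_I^\perp$ pointwise. The subspace $B\otimes\cM$ is nondegenerate and already has negative index $p$, so its orthogonal complement is positive semidefinite. The projection of $gB\otimes x$ to this subspace is $B\otimes t_{w(g)}x$. Hence, for every $x\in\cM$, the kernel
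\begin{equation}\label{eq:psd}
(x,t_{w(g^{-1}h)}x)-(t_{w(g)}x,t_{w(h)}x)
\end{equation}
is positive semidefinite on $G_A$.

\subsection{Splitting a vertex}
A \emph{splitting} $A'$ of $A$ at a vertex $v$ is obtained as follows. Replace $v$ by two vertices $v_1,v_2$ joined by a simple edge. Attach each edge at $v$, with its entries unchanged, to one of $v_1,v_2$. The roots $\beta_v=\alpha_{v_1}+\alpha_{v_2}$ and $\beta_i=\alpha_i$ ($i\neq v$) of $A'$ satisfy the hypotheses of Theorem~\ref{thm:marquis}, and their Cartan matrix is $A$. So we get a homomorphism $G_A\to G_{A'}$.

Let $\Lambda(A)$ be the graph formed by all the vertices and the simple edges of the Dynkin diagram. An \emph{internal path} in a graph is a path, possibly closed, whose ends have degree at least $3$ and whose other vertices have degree $2$. A splitting is \emph{admissible} if the edge $v_1v_2$ lies on an internal path of $\Lambda(A')$. We will use the condition
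\begin{equation}\tag{$*$}
\text{no matrix obtained from $A$ by deleting one vertex is spherical.}
\end{equation}

\begin{Proposition}\label{prop:descent}
Suppose that $A$ satisfies $(*)$ and that $A'$ is an admissible splitting of $A$. Then $A'$ satisfies $(*)$. If $A'$ is flexible, then so is $A$.
\end{Proposition}
\begin{proof}
If deleting a vertex of $A'$ left a spherical matrix, all but one of the $\beta_i$ would lie in a finite root system. This contradicts $(*)$ for $A$.

Let $W_A$ be the group generated by the reflections in the $\beta_i$. We claim that the orbit $W_A\alpha_{v_1}$ contains infinitely many positive roots. If not, choose a positive root $\gamma=\sum n_i\alpha_i$ of maximal height in it. Then $n_{v_1}=n_{v_2}+1$, and $\la\beta_i^\vee,\gamma\ra\geq0$ for all $i$. For $i\neq v_1,v_2$ this inequality reads
\begin{equation}\label{eq:dom}
2n_i\geq\sum_{j\neq i}|a'_{ij}|n_j.
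\end{equation}
In particular, $n_i>0$ whenever $i$ has a neighbour with positive coefficient.

If $n_{v_2}>0$, then all coefficients are positive. On each component $K$ of the diagram of $A$ with $v$ deleted, the positive vector $n=(n_i)_{i\in K}$ satisfies $A_Kn\geq0$ and $A_Kn\neq0$. By \cite[Theorem~4.3]{Kac}, every such $K$ is spherical. This contradicts $(*)$.

If $n_{v_2}=0$, then $\la\beta_v^\vee,\gamma\ra\geq0$ reads $\sum_{i\neq v}|a_{vi}|n_i\leq1$. So $v_1$ has at most one neighbour besides $v_2$. If it has one, that neighbour has coefficient $1$, and no other neighbour of $v$ has positive coefficient. By \eqref{eq:dom}, that neighbour has in turn at most one further neighbour, again with coefficient $1$, and so on. Thus $v_1$ begins a path that is joined to the rest of the diagram only by the edge $v_1v_2$. This contradicts admissibility, and the claim follows.

By symmetry, $W_A\alpha_{v_2}$ also contains infinitely many positive roots. The reflection in $\beta_v$ sends $\alpha_{v_1}$ to $-\alpha_{v_2}$. So the same is true of the orbit of each of the four roots $\pm\alpha_{v_1},\pm\alpha_{v_2}$.

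We finish with Mautner's argument. Let $G_{A'}$ act with unbounded orbits, and let $o$ be a point fixed by its Borel subgroup. We may assume that the affine span of the orbit of $o$ is dense. The Borel subgroup of $G_A$ also fixes $o$, so it suffices to show that $G_A$ has unbounded orbits. Otherwise $G_A$ fixes a point $p$.

Let $\gamma$ be one of the four roots, and let $u\in X_\gamma$. Choose a finite affine combination $p'$ of translates of $o$ with $\|p-p'\|<\eps$. By the claim and Lemma~\ref{lem:deep}, there is $w\in W_A$ such that $X_{w\gamma}$ fixes $p'$. Lift $w$ to an element $n$ in the image of $G_A$. Then
$$\|up-p\|=\|nun^{-1}p-p\|<2\eps.$$
So all four root subgroups fix $p$. Together with the image of $G_A$ they generate $G_{A'}$. Hence $G_{A'}$ fixes $p$, a contradiction.
\end{proof}

\subsection{Passing to a limit}
When $Z=\emptyset$, the next proposition says that $\nu(D)=1$ implies flexibility. This is the Lorentzian obstruction of \cite{CLT}. The general case is needed for $q=2$.

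\begin{Proposition}\label{prop:limit}
Let $D$ be a weighting of $A$. Let $Z$ be a set of vertices, each lying on exactly two edges, both simple, and let $J$ be its complement. Define $A_L$ and $D_L$ by stretching each vertex of $Z$ into a simply-laced path with $L+1$ vertices. Suppose that
\begin{itemize}
\item[(i)] the principal submatrix $D_J$ has an eigenvalue $\mu>\theta$;
\item[(ii)] the second largest eigenvalue of $D_L$ has upper limit at most $\theta$ as $L\to\infty$.
\end{itemize}
Then $A$ is flexible.
\end{Proposition}
\begin{proof}
Repeated splitting gives homomorphisms $\phi_L\colon G_A\to G_{A_L}$. Let $\cM_L$ be the module attached to $D_L$, and write $|\cdot|$ for its Euclidean norm. Let $x$ be a $\mu$-eigenvector of $D_J$, normalized by $(x,x)=-1$, and view it in each $\cM_L$. Put
$$m_L(g)=t_{w(\phi_L(g))}x,\qquad\kappa_L(g,h)=-(x,m_L(g^{-1}h)).$$

We first show that $|m_L(g)|$ is bounded in $L$, for fixed $g$. Let $I$ be a single vertex or one of the stretched paths, and let $u\in W_I$. The operator $t_u$ is the identity on $\cM_I^\perp$, and a contraction of $\cM_I$ for the form $(\cdot,\cdot)$. The matrix of the form on $\cM_I$ has spectrum in $[1-2/\theta,1+2/\theta]$, and the matrices $D_L$ have bounded norm. So the projection onto $\cM_I$ along $\cM_I^\perp$ is uniformly bounded. Hence the Euclidean norm of $t_u$ is at most a constant $K$ independent of $L$, $I$ and $u$.

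Write $g$ as a product of $n$ elements of the groups $G_i$. Then $w(\phi_L(g))$ lies in a product $W_{I_1}\cdots W_{I_n}$ of subgroups of the above kind. By the deletion condition it equals $u_1\cdots u_n$, with $u_l\in W_{I_l}$ and with lengths adding up. Therefore $|m_L(g)|\leq K^n|x|$.

Let $\kappa$ be the pointwise limit of the $\kappa_L$ along a subsequence. It is symmetric and left-invariant, and $\kappa(1,b)=1$ for $b\in B$. By (ii) there are $\eps_L\to0$ such that the form $(m,m)+\eps_L|m|^2$ on $\cM_L$ has negative index at most $1$. By \eqref{eq:psd}, the kernel
$$-\kappa_L(g,h)+\eps_L\,m_L(g)\cdot m_L(h)$$
has at most one negative square. These kernels converge to $-\kappa$, which therefore has at most one negative square. By Lemma~\ref{lem:log}, the function $\psi(g)=\log|\kappa(1,g)|$ is conditionally negative definite. It vanishes on $B$.

It remains to see that $\psi$ is unbounded. For $w\in W_J$, with lift $\tilde w\in\la\tilde s_j:j\in J\ra$, we have $\kappa_L(1,\tilde w)=-(x,t_wx)$, which does not depend on $L$. By the Hecke relations, the convex hull of $\{t_w:w\in W_J\}$ is closed under products. It contains
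$$P=\frac1{|J|}\sum_{j\in J}\frac{1+qt_j}{1+q},\qquad\text{and}\qquad Px=\Bigl(1+\frac{\mu/\theta-1}{|J|}\Bigr)x.$$
So $(x,P^nx)\to-\infty$, and $(x,t_wx)$ is unbounded on $W_J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonT}]
For a finite graph, $\nu$ refers to its adjacency matrix. Deleting a vertex lowers $\nu$ by at most $1$, and never raises it, by interlacing. Deleting an edge also lowers $\nu$ by at most $1$, since it subtracts a matrix with one positive eigenvalue.

\emph{Step 1: multiple edges.} By hypothesis $\nu(D(A))\geq1$. Set the entries of the multiple edges to zero, one edge at a time. If $\nu=1$ at some stage, Proposition~\ref{prop:limit} applies with $Z=\emptyset$. So we may assume that $\Lambda=\Lambda(A)$ has $\nu(\Lambda)\geq2$. By interlacing, $A$ then satisfies $(*)$. By Proposition~\ref{prop:descent}, it now suffices to reach a flexible matrix by admissible splittings. From here on we always use the weighting given by the graph of simple edges.

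\emph{Step 2: vertices of large degree.} If a vertex $v$ has degree at least $4$ in $\Lambda$, split it so that each of $v_1,v_2$ receives at least two of its simple edges. This splitting is admissible. It lowers $\nu$ by at most $1$, because $\Lambda$ with $v$ deleted is an induced subgraph of the new graph. It also lowers the sum of $\max(\deg-3,0)$ over all vertices. Repeat this step. If $\nu=1$ at some stage, we are done as before. So we may assume that all degrees in $\Lambda$ are at most $3$, and that $\nu(\Lambda)\geq2$.

\emph{Step 3: internal paths.} Choose one edge on each internal path of $\Lambda$, and let $\mathcal E$ be the set of chosen edges. For $E\subseteq\mathcal E$, form a graph $\Lambda_E$ by deleting each edge of $E$ and attaching an infinite ray to each of its two ends. Let $\nu(\Lambda_E)$ be the supremum of $\nu$ over the finite induced subgraphs. Adding one edge to $E$ lowers this number by at most $1$.

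Each component of $\Lambda_{\mathcal E}$ is a cycle or a subgraph of the tree formed by three rays with a common origin. On that tree the function $2^{-l/2}$, where $l$ is the distance to the origin, is a positive eigenfunction with eigenvalue $3/\sqrt2=\theta(2)\leq\theta$. Hence $\nu(\Lambda_{\mathcal E})=0$. Since $\nu(\Lambda_\emptyset)\geq2$, there is a set $E$ with $\nu(\Lambda_E)=1$.

Subdivide each edge of $E$ by $2n+1$ new vertices. This is a sequence of admissible splittings. Let $Z$ be the set of midpoints. Deleting $Z$ leaves an induced subgraph of $\Lambda_E$, and these subgraphs exhaust $\Lambda_E$ as $n$ grows. So we can fix $n$ for which condition (i) of Proposition~\ref{prop:limit} holds.

To check (ii), suppose that for arbitrarily large $L$ the matrix $D_L$ has orthonormal eigenvectors $f_1,f_2$ with eigenvalues at least $\theta+\eps$. Each stretched path has a vertex at which $f_1^2+f_2^2\leq2/(L+1)$. Setting the coordinates at these $|Z|$ vertices to zero moves each unit vector in the span of $f_1,f_2$ by $O(L^{-1/2})$. So for large $L$, the graph with these vertices deleted has $\nu\geq2$. But it is an induced subgraph of $\Lambda_E$, a contradiction. Thus Proposition~\ref{prop:limit} applies, and the subdivided matrix is flexible.
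\end{proof}

\section{Proof of the main theorem and its corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\rho(A)<\theta(q)$. We apply Theorem~\ref{thm:kassabov} to the subgroups $G_i$. Since $A$ is indecomposable and $d\geq2$, each $G_i$ lies in a quotient of a Steinberg group of rank $2$. That quotient has property $(T)$ by Theorem~\ref{thm:EJK}. By \S~\ref{sec:groups} and Theorem~\ref{thm:angle},
$$\orth(G_i,G_j)\leq\frac{\sqrt{a_{ij}a_{ji}\,q}}{q+1}=\frac{D(A)_{ij}}{\theta(q)}\qquad(i\neq j).$$
The matrix $1-D(A)/\theta(q)$ is positive definite, so $\dbG_A(R)$ has property $(T)$.

Suppose that $\rho(A)\geq\theta(q)$. A proper ideal of least index is maximal, so $R$ maps onto $\dbF_q$. Hence $\dbG_A(R)$ maps onto $\dbG_A(\dbF_q)$, which does not have property $(T)$ by Theorem~\ref{thm:nonT}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) We have $\rho(A)^2\leq M(d-1)^2$, with equality if $a_{ij}=-M$ for $i<j$ and $a_{ij}=-1$ for $i>j$. The inequality $M(d-1)^2<q+2+1/q$ is equivalent to $q\geq M(d-1)^2-2$.

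(b) We have $m(\dbZ)=2\leq m(R)$ and $\theta(2)=3/\sqrt2$. Affine matrices have $\rho=2$. The diagram $E_n$ is a finite subgraph of the tree with three rays in Step~3 above, so it has $\rho<3/\sqrt2$.

(c) Let $n\geq2$ be the least integer with $\theta(n)>\rho(A)$. Put $f=\prod_{2\leq r<n}(t^r-t)$ and $R=\dbZ[t,1/f]$. The polynomial $f$ vanishes on every field with fewer than $n$ elements, so $m(R)\geq n$ and $\dbG_A(R)$ has property $(T)$. If $|F|\geq n$, sending $t$ to a generator of $F^\times$ maps $R$ onto $F$. The image in $\dbG_A(F)$ of a fixed finite generating set of $\dbG_A(R)$ has the required properties.
\end{proof}

\begin{thebibliography}{AAA}

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property $(T)$}, Cambridge Univ. Press, 2008.

\bibitem[CLT]{CLT} P.-E. Caprace, A. Lou\'e and A. Thom, \emph{Metric structure in Hecke-induced modules for groups acting on buildings}, preprint (2026), arXiv:2611.30901.

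\bibitem[CT]{CT} P.-E. Caprace and A. Thom, \emph{On the Howe--Moore property for automorphism groups of buildings}, preprint (2026), arXiv:2606.27993.

\bibitem[CIK]{CIK} C. Curtis, N. Iwahori and R. Kilmoyer, \emph{Hecke algebras and characters of parabolic type of finite groups with $(B,N)$-pairs}, Publ. Math. IH\'ES 40 (1971), 81--116.

\bibitem[DJ]{DJ} J. Dymara and T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002), 579--627.

\bibitem[EJ]{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property $(T)$ for noncommutative universal lattices}, Invent. Math. 179 (2010), 303--347.

\bibitem[EJK]{EJK} M. Ershov, A. Jaikin-Zapirain and M. Kassabov, \emph{Property $(T)$ for groups graded by root systems}, Mem. Amer. Math. Soc. 249 (2017), no. 1186.

\bibitem[ER]{ER} M. Ershov and A. Rall, \emph{Property $(T)$ for Kac-Moody groups over rings}, with an appendix by Z. Zhang, arXiv:1708.01968.

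\bibitem[FaH]{FaH} J. Faraut and K. Harzallah, \emph{Distances hilbertiennes invariantes sur un espace homog\`ene}, Ann. Inst. Fourier 24 (1974), 171--217.

\bibitem[FH]{FH} W. Feit and G. Higman, \emph{The nonexistence of certain generalized polygons}, J. Algebra 1 (1964), 114--131.

\bibitem[HS]{HS} A. J. Hoffman and J. H. Smith, \emph{On the spectral radii of topologically equivalent graphs}, Recent advances in graph theory, Academia, Prague, 1975, 273--281.

\bibitem[Kac]{Kac} V. Kac, \emph{Infinite-dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.

\bibitem[Ka]{Ka} M. Kassabov, \emph{Subspace arrangements and property $(T)$}, Groups Geom. Dyn. 5 (2011), 445--477.

\bibitem[Li]{Li} Y. Li, \emph{Quantum groups and edge contractions}, arXiv:2308.16306.

\bibitem[Ma1]{Ma1} T. Marquis, \emph{Around the Lie correspondence for complete Kac--Moody groups and Gabber--Kac simplicity}, Ann. Inst. Fourier 69 (2019), arXiv:1509.01976.

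\bibitem[Ma2]{Ma2} T. Marquis, \emph{An introduction to Kac--Moody groups over fields}, European Math. Soc., 2018.

\bibitem[Op]{Op} I. Oppenheim, \emph{Vanishing of cohomology and property $(T)$ for groups acting on weighted simplicial complexes}, Groups Geom. Dyn. 9 (2015), 67--101.

\bibitem[St]{St} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.

\bibitem[Ste]{Ste} A. Stepanov, \emph{Elementary calculus in Chevalley groups over rings}, J. Prime Res. Math. 9 (2013), 79--95.

\end{thebibliography}
\end{document}
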